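# The dimension of discrete subgroups of semisimple Lie groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X=G/K$ be a symmetric space of noncompact type, dimension $D$ and rank $k$. Suppose that $G$ is simple, $k\ge2$, and $\Gamma\backslash X$ is a noncompact manifold with injectivity radius bounded below. We prove that the cohomological and asymptotic dimensions of $\Gamma$ are at most $D-k$, which is sharp. We also prove that every lattice of $\mathbb Q$–rank $q$ in a semisimple group has asymptotic dimension exactly $D-q$. Both results use a general comparison: a finite asymptotic dimension exceeds the cohomological dimension by at most one, and does not exceed it if the top $\ell^2$–homology vanishes. In particular, the asymptotic dimension of a mapping class group equals its virtual cohomological dimension.

## 1. Introduction and main results

Let $G$ be a connected semisimple Lie group with trivial center and no compact factors. Let $X=G/K$ be its symmetric space, of dimension $D$ and rank $k$, and let $\Gamma\subset G$ be discrete. Two integers measure how much of $X$ the group $\Gamma$ occupies: its virtual cohomological dimension and its asymptotic dimension. Both equal $D$ if $\Gamma$ is cocompact. Otherwise they can drop. For instance, both equal $1$ for the modular group.

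Give a countable group $\Gamma$ a proper left invariant metric. Then $\operatorname{asdim}\Gamma\le n$ means that for every $r$, there is a cover of $\Gamma$ by uniformly bounded sets such that each set of diameter at most $r$ meets at most $n+1$ of them. We will use the following known bounds.

**Proposition 1.1** ([CG], [Ji], [Dr]). *Every discrete subgroup of $G$ has asymptotic dimension at most $D$. Every group that is virtually of type FP satisfies $\operatorname{vcd}\Gamma\le\operatorname{asdim}\Gamma$.*

There are two natural problems about improving these bounds.

The first concerns groups of infinite covolume in higher rank, whose dimension is expected to be at most $D-k$ under suitable hypotheses. Connell, McReynolds and Wang [CMW] obtained a gap for the homological dimension when the injectivity radius is bounded below, but their codimension is only a fraction of $k$.

The second concerns lattices. A lattice of $\mathbb Q$–rank $q$ has $\operatorname{vcd}=D-q$ [BS]. (A nonuniform irreducible factor of real rank one contributes $1$ to $q$.) Its asymptotic dimension therefore lies between $D-q$ and $D$ [Ji], and the problem is to find the value. This is a case of the general question of whether a finite asymptotic dimension must agree with the cohomological dimension. For mapping class groups, finiteness is due to Bestvina, Bromberg and Fujiwara [BBF], and equality is known in genus at most $2$ [BF]. The best general upper bound known to us is quadratic in the complexity of the surface [BHS].

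**Theorem A** (Dimension of discrete subgroups).

1. *Let $G$ be simple of rank $k\ge2$, and let $\Gamma\subset G$ be discrete and torsion-free. If $\Gamma\backslash X$ is noncompact and its injectivity radius is bounded below, then*
$$\operatorname{cd}\Gamma\le D-k\qquad\text{and}\qquad\operatorname{asdim}\Gamma\le D-k.$$
*Equality occurs in $\mathrm{PSL}(k+1,\mathbb R)$ for every $k\ge 2$.*
2. *Every lattice $\Gamma$ of $\mathbb Q$–rank $q$ in a semisimple group $G$ has $\operatorname{asdim}\Gamma=D-q$.*

Part 1 needs no finite generation. It applies to every subgroup of infinite index in a torsion-free cocompact lattice. Part 2 gives, for example, $\operatorname{asdim}\mathrm{SL}(n,\mathbb Z)=n(n-1)/2$.

Theorem A follows from two results. The first is geometric. Its proof adapts the construction by opposite flats that Leuzinger and Young [LY1] used to show that horospheres are highly Lipschitz connected.

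**Theorem B** (Vanishing below the rank). *In the setting of Theorem A(1), $\operatorname{cd}\Gamma\le D-k$ and $H_{D-k}(\Gamma;\ell^2\Gamma)=0$.*

The second holds for arbitrary groups.

**Theorem C** (Asymptotic and cohomological dimension). *Let $n\ge1$, and let $\Gamma$ be a countable group with $\operatorname{cd}\Gamma\le n$ and finite asymptotic dimension. Then $\operatorname{asdim}\Gamma\le n+1$. If $H_n(\Gamma;\ell^2\Gamma)=0$, then $\operatorname{asdim}\Gamma\le n$.*

When $\Gamma$ has type FP, the last hypothesis says that the $\ell^2$–Betti number $b_n^{(2)}(\Gamma)$ vanishes.

**Corollary 1.2.** *The mapping class group of an orientable surface of genus $g$ with $p$ punctures, $2g-2+p>0$, has asymptotic dimension equal to its virtual cohomological dimension. The fundamental group of a closed aspherical $n$–manifold has asymptotic dimension $n$ or $\infty$.*

*Remark 1.3.* Theorem A(1) needs some hypothesis beyond infinite covolume, since a cusp subgroup of a $\mathbb Q$–rank $1$ lattice has dimension $D-1$. We do not decide whether Zariski density can replace the bound on the injectivity radius. Nor do we decide whether the value $n+1$ occurs in Theorem C.

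## 2. Sketch of proof

The key step in [LY1] contracts a set of chambers at infinity inside the apartments that join them to one well-chosen opposite chamber. Repeating this simplex by simplex gives a map to $X_\infty$, and geodesic rays turn that map into a homotopy in $X$.

In [LY1], the chambers point out of a horoball. For Theorem B we use chambers that point away from the orbit of $\Gamma$. Infinite covolume makes such chambers abundant (Section 3.2). We choose the opposite chambers at random, in the spirit of the random flats of [LY2], so that all the resulting apartments consist of such chambers (Section 3.3). The rays then push the $(k-1)$–skeleton of $\Gamma\backslash X$ properly to infinity, and Poincaré duality bounds the dimension (Section 3.4). In degree $k$, the only obstructions are integrals over flats, and these vanish for $L^2$ forms (Section 3.5).

For Theorem C, we take from [LY1] only the device of working on an infinite simplex, with estimates that depend on the diameter of a face. Given a slowly varying map from $\Gamma$ to an $N$–dimensional complex, we try to push it off the top simplices. This is possible if the obstruction cocycle has an integral primitive whose bound is independent of the scale. The use of bounded integral cochains here is due to Dranishnikov [Dr].

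If $N>\operatorname{cd}\Gamma$, the obstruction has an unbounded integral primitive. It also has a bounded real primitive, because the map varies slowly. We combine the two by rounding, an idea also used in [CDMW]. Taking integer parts suffices except in the last dimension, where we use $\ell^2$–homology and vector balancing.

## 3. Proof of Theorem B

### 3.1. Preliminaries and standing assumptions

In this section $G$ is simple, $k\ge2$, and $M=\Gamma\backslash X$ is as in Theorem A(1). Let $\pi\colon X\to M$ be the projection. Let $B_R\subset M$ be the closed $R$–ball about a base point, empty if $R<0$.

Unit balls in $M$ have volume bounded below, so $M$ has infinite volume. Since $M$ has bounded geometry, it has a triangulation with simplices of bounded diameter and links of bounded size [At]. We lift it to $X$. Fix $J$ such that each simplex has at most $J$ faces and lies in at most $J$ simplices, counting itself.

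The boundary $X_\infty$ is a spherical building of dimension $k-1$. Let $F_0=\exp(\mathfrak a)K$ be the standard flat, and let $\mathfrak a^+$ be its closed positive chamber. For $x\in X$ and a chamber $\mathfrak e\subset X_\infty$, let $W_{x,\mathfrak e}\colon\mathfrak a^+\to X$ be the Weyl chamber based at $x$ and asymptotic to $\mathfrak e$. Let $\nu_x$ be the unique probability measure on chambers that is invariant under the stabilizer of $x$. Convexity and continuity of the Poisson kernel give
$$d(W_{x,\mathfrak e}(a),W_{y,\mathfrak e}(a))\le d(x,y),\qquad \nu_y\le C_t\,\nu_x\ \text{ if }d(x,y)\le t.\tag{3.1}$$

Almost every chamber is opposite to a given one, and the opposite pairs form one open $G$–orbit. Call a set $\mathcal N$ of flats *null* if $\{g\mid gF_0\in\mathcal N\}$ is a Borel set of Haar measure zero. Then $\nu_x\otimes\nu_x$–almost every pair of chambers spans a flat outside $\mathcal N$.

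We use the uniform decay of matrix coefficients in higher rank [Co], [Oh]. There are $C,c>0$ such that, for every unitary representation of $G$ without nonzero invariant vectors and all $K$–invariant vectors $\xi,\eta$,
$$|\langle \exp(a)\xi,\eta\rangle|\le Ce^{-c|a|}\|\xi\|\|\eta\|\qquad(a\in\mathfrak a).\tag{3.2}$$
This applies to $L^2(G)$ and to $L^2(\Gamma\backslash G)$.

### 3.2. Escaping chambers

**Lemma 3.1.** *For every $x$ and $\nu_x$–almost every $\mathfrak e$, the map $\pi\circ W_{x,\mathfrak e}$ is proper. For every $R$,*
$$\nu_x\{\mathfrak e\mid \pi\circ W_{x,\mathfrak e}\text{ meets }B_R\}\longrightarrow0\quad\text{as }\pi(x)\to\infty.$$

*Proof.* Let $u_{a,R}(x)=\nu_x\{\mathfrak e\mid\pi W_{x,\mathfrak e}(a)\in B_R\}$. This is a function on $M$, obtained by translating $1_{B_R}\in L^2(\Gamma\backslash G)$ by $\exp a$ and averaging over $K$. By (3.2), $\|u_{a,R}\|_2\le C_Re^{-c|a|}$.

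By (3.1), $u_{a,R}(x)\le C u_{a,R+1}(y)$ whenever $d(x,y)\le1$. Integrating over a unit ball of $M$ gives
$$\sup u_{a,R}\le C'_Re^{-c|a|}.$$

Let $\mathcal A$ be a maximal $1$–separated subset of $\mathfrak a^+$. If $\pi W_{x,\mathfrak e}(a)\in B_R$, then $\pi W_{x,\mathfrak e}(a')\in B_{R+1}$ for some $a'\in\mathcal A$ within distance $1$ of $a$. The series $\sum_{a\in\mathcal A}e^{-c|a|}$ converges, so the Borel–Cantelli lemma gives the first claim. Only terms with $|a|\ge d(\pi(x),B_{R+1})$ contribute, which gives the second. ∎

### 3.3. Choosing opposite flats

The next lemma is the contraction used in [LY1].

**Lemma 3.2.** *Let $U\subset X_\infty$ be a union of finitely many apartments that contain a common chamber $\mathfrak d$. Then $U$ is $(k-2)$–connected, and these apartments generate $H_{k-1}(U)$.*

*Proof.* Each of the apartments contains exactly one chamber opposite to $\mathfrak d$, and is determined by it. Remove the interiors of these chambers. What remains contracts to the barycenter of $\mathfrak d$ along Tits geodesics. Thus $U$ is homotopy equivalent to a wedge of $(k-1)$–spheres, one for each apartment. ∎

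Choose a point $x_\sigma$ in each simplex $\sigma$ of $X$, equivariantly.

**Lemma 3.3.** *Let $\mathcal N$ be a $\Gamma$–invariant null set of flats. One can assign, equivariantly, a finite union of chambers $U_\sigma\subset X_\infty$ to each simplex $\sigma$ of dimension at most $k$ so that:*

1. *$U_{\sigma'}\subset U_\sigma$ whenever $\sigma'\subset\sigma$.*
2. *If $\dim\sigma=0$, then $U_\sigma$ is a chamber. Otherwise it is a union of apartments through a common chamber, none of which bounds a flat in $\mathcal N$.*
3. *The cone $V_\sigma=\bigcup_{\mathfrak e\subset U_\sigma}W_{x_\sigma,\mathfrak e}(\mathfrak a^+)$ maps properly to $M$. Each compact subset of $M$ meets $\pi(V_\sigma)$ for only finitely many orbits of simplices $\sigma$.*

*Proof.* Choose a random chamber $\mathfrak d_\sigma$ with law $\nu_{x_\sigma}$, independently for one simplex in each orbit, and extend equivariantly. Distinct faces of a simplex lie in distinct orbits, so their chambers are independent.

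We define lists $\mathcal C(\sigma)$ of chambers inductively. For a vertex, the list consists of $\mathfrak d_\sigma$. Otherwise, take each entry $\mathfrak e$ of the list of each proper face, and list the chambers of the apartment spanned by $\mathfrak d_\sigma$ and $\mathfrak e$, indexed by their Weyl distance from $\mathfrak d_\sigma$. Since $\mathfrak e$ is independent of $\mathfrak d_\sigma$, the two are almost surely opposite. Let $U_\sigma$ be the union of the listed chambers.

The lists have bounded length. Each entry is a $G$–equivariant function of $(\mathfrak d_{\sigma'})_{\sigma'\subset\sigma}$. Suppose for a moment that all these chambers had law $\nu_{x_\sigma}$. Then the law of each entry would be invariant under the stabilizer of $x_\sigma$, so it would equal $\nu_{x_\sigma}$. By (3.1), the actual law of each entry is therefore at most $C\nu_{x_\sigma}$, with $C$ independent of $\sigma$. In particular, almost surely the flats used avoid $\mathcal N$, and $V_\sigma$ maps properly to $M$ by Lemma 3.1.

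Let $p_0=\frac12(2J)^{-J}$. By Lemma 3.1, we can choose numbers $R_\sigma$, tending to infinity as $\pi(\sigma)\to\infty$, such that $\pi(V_\sigma)$ meets $B_{R_\sigma}$ with probability at most $p_0$. Finitely many of them may be negative. Let $\mathcal B_\sigma$ be this event, together with the null event that one of the almost sure conditions above fails for $\sigma$.

It remains to avoid all the events $\mathcal B_\sigma$ at once. Enumerate the orbits of simplices and fix their chambers one at a time. Each choice affects at most $J$ events. By Markov's inequality, some choice multiplies the conditional probability of each of these by at most $2J$.

Each $\mathcal B_\sigma$ depends on at most $J$ choices. Once they are made, its conditional probability is $0$ or $1$, and it is at most $(2J)^Jp_0<1$. So no $\mathcal B_\sigma$ occurs, and all three properties hold. ∎

### 3.4. Pushing the $(k-1)$–skeleton to infinity

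Take sets $U_\sigma$ as in Lemma 3.3. By Lemma 3.2, we can construct, one skeleton at a time, an equivariant map
$$\Omega\colon X^{(k-1)}\to X_\infty\qquad\text{with }\Omega(\sigma)\subset U_\sigma.$$
Let $\Phi(x,t)$ be the point at distance $t$ from $x$ on the ray toward $\Omega(x)$. If $x\in\sigma$, then $\Phi(x,t)$ is within $\operatorname{diam}\sigma$ of a point of $V_\sigma$ at distance $t$ from $x_\sigma$. By Lemma 3.3(3), the induced map
$$M^{(k-1)}\times[0,\infty)\to M$$
is proper.

Approximate $\Phi$ equivariantly by a cellular map, keeping it fixed at time $0$ and moving points a bounded distance. The suitably oriented image of $\sigma\times[0,\infty)$ is a locally finite simplicial chain $\Theta\sigma$, and
$$\partial\Theta\sigma+\Theta\partial\sigma=\sigma\qquad(\dim\sigma\le k-1).$$
By properness, $\Theta$ acts on the locally finite chains of $M$ with coefficients in any $\mathbb Z\Gamma$–module $V$. Hence $H_j^{\mathrm{lf}}(M;V)=0$ for $j\le k-1$.

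The manifold $M$ is oriented and aspherical, so Poincaré duality gives $H^{D-j}(\Gamma;V)=0$ for these $j$. Thus $\operatorname{cd}\Gamma\le D-k$.

### 3.5. The $\ell^2$–homology in degree $D-k$

**Lemma 3.4.** *If $\alpha$ is a smooth closed square-integrable $k$–form on $X$, then $\int_{gF_0}\alpha=0$ for almost every $g\in G$.*

*Proof.* For $\chi\in C_c(G)$ and a square-integrable $k$–form $\lambda$, let
$$I(\lambda)=\int_G\chi(g)\int_{gF_0}\lambda\;dg.$$
Dominate $|\chi|$ by a compactly supported right $K$–invariant function, and apply (3.2) to $L^2(G)$. This gives
$$\int_{\mathfrak a}\int_G|\chi(g)|\,|\lambda|(g\exp(a)K)\,dg\,da\le C_\chi\|\lambda\|_2.$$
So $I$ is well defined and continuous. By Stokes' theorem, it vanishes on differentials of compactly supported forms.

The number $D-k$ counts the positive roots with multiplicity. The root system is irreducible of rank $k\ge2$, so $D-k>k$. By Borel's theorem [Bo], $X$ has no nonzero $L^2$ harmonic forms outside degree $D/2$. The Hodge–Kodaira decomposition now shows that $\alpha$ is an $L^2$ limit of differentials of compactly supported forms. Thus $I(\alpha)=0$ for every $\chi$. ∎

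By Poincaré duality, $H_{D-k}(\Gamma;\ell^2\Gamma)=H^k_c(M;\ell^2\Gamma)$. A class in this group is represented by a square-summable real $k$–cocycle $\omega$ on $X$ that is supported on finitely many orbits. We need a primitive of the same kind.

Take an invariant smooth partition of unity $(\chi_v)$ subordinate to the open stars, and set
$$\alpha=\sum\omega(v_0,\dots,v_k)\,\chi_{v_0}\,d\chi_{v_1}\wedge\dots\wedge d\chi_{v_k}.$$
This form is closed and square-integrable. For a sufficiently large closed invariant cocompact set $Y\subset X$, both $\omega$ and $\alpha$ vanish outside $Y$, and they define the same class in $H^k(X,X\setminus Y;\mathbb R)$.

By Lemma 3.4, there is a null set $\mathcal N$ of flats outside which $\int_F\alpha=0$. Since $\Gamma$ is countable, we may take $\mathcal N$ invariant. Construct $\Omega$, $\Phi$ and $\Theta$ using this $\mathcal N$.

Let $\sigma$ be a $k$–simplex. The locally finite cycle $\sigma-\Theta\partial\sigma$ defines a class in
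$$H_k(X,X\setminus Y)\cong H_{k-1}(X\setminus Y).$$
Up to sign, this class is represented by $\Phi(\partial\sigma,t)$ for large $t$.

For such $t$, following rays from $x_\sigma$ for time $t$ defines a map $i_t\colon U_\sigma\to X\setminus Y$. By (3.1) and Lemma 3.3(3), the maps $\Phi(\cdot,t)$ and $i_t\circ\Omega$ on $\partial\sigma$ are homotopic in $X\setminus Y$. For the same reason, if $F$ is a flat bounded by one of the apartments that define $U_\sigma$, then $i_t|_{F_\infty}$ is homotopic in $X\setminus Y$ to a large round sphere in $F$.

By Lemma 3.2, the class of $\sigma-\Theta\partial\sigma$ is therefore an integer combination $\sum n_F[F]$ of flats outside $\mathcal N$. Hence
$$\omega(\sigma)-\omega(\Theta\partial\sigma)=\sum n_F\int_F\alpha=0,$$
so $\omega\circ\Theta$ is a primitive of $\omega$. By properness, it is supported on finitely many orbits, and on each orbit it is a finite linear combination of translates of $\omega$. It is thus square-summable. This proves Theorem B. ∎

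## 4. Proof of Theorem C

### 4.1. Preliminaries and standing assumptions

Let $\Gamma$ and $n$ be as in Theorem C. Let $C_*$ be the ordered chain complex of the infinite simplex with vertex set $\Gamma$, so that a $j$–simplex is a tuple in $\Gamma^{j+1}$. In each dimension, there are finitely many orbits of simplices of diameter at most $R$. We write $\delta$ for the coboundary.

Let $P_*$ be a free resolution of $\mathbb Z$ over $\mathbb Z\Gamma$ with $P_j=0$ for $j>n$ [Br, VIII.2]. Its modules need not be finitely generated. Choose equivariant chain maps $\varphi\colon C_*\to P_*$ and $\psi\colon P_*\to C_*$, and an equivariant homotopy $h$ with
$$1-\psi\varphi=\partial h+h\partial.\tag{4.1}$$

Call $N$ *admissible* if $N\ge n+2$, or if $N=n+1$ and $H_n(\Gamma;\ell^2\Gamma)=0$. Since $\operatorname{asdim}\Gamma$ is finite, it suffices to prove that
$$N\text{ admissible and }\operatorname{asdim}\Gamma\le N\quad\Longrightarrow\quad\operatorname{asdim}\Gamma\le N-1.\tag{4.2}$$

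### 4.2. Rounding

The first assertion of the next lemma is the Komlós conjecture. It was proved by Guo, Fang and Lu [GFL], and the argument below follows the simplification of Karingula and Lovett [KL]. We cite both from memory and therefore give the proof in full. The second assertion uses the binary rounding of [LSV].

**Lemma 4.1.** *Let $v_1,\dots,v_l\in\mathbb R^d$ have Euclidean norm at most $1$. There are signs $\epsilon_i$ with $\|\sum\epsilon_iv_i\|_\infty\le30$. Moreover, for any reals $y_i$ there are integers $m_i$, with $m_i=0$ whenever $y_i=0$, such that $\|\sum(y_i-m_i)v_i\|_\infty\le31$.*

*Proof.* Let $p$ be a probability density with bounded support on $\mathbb R^d\times\{0,1\}^j$, and let $\mu$ be its mean. For $u\in\mathbb R^d$, set $\Delta(p,u)=\frac12\int|p(x+u)-p(x)|\,dx$.

We claim that if $\Delta(p,6v_i)\le\frac13$ for all $i\le l$, then there are signs such that $\mu+\sum\epsilon_iv_i$ lies in the convex hull of $\{p>0\}$. We use induction on $l$, for all $j$ at once. The case $l=0$ is clear.

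Let $v=3v_l$, and define a probability density with one more binary coordinate by
$$p'(x,0)=\tfrac12\max\{p(x+v),p(x-v)\},\qquad p'(x,1)=\tfrac12\min\{p(x+v),p(x-v)\}.$$
Sorting a pair of numbers does not increase $\ell^1$ distances, so $\Delta(p',u)\le\Delta(p,u)$. The mean of $p'$ is $(\mu,b)$, where $b=\frac12(1-\Delta(p,2v))\ge\frac13$. By induction, there is a convex combination
$$\Big(\mu+\sum_{i<l}\epsilon_iv_i,\ b\Big)=\sum_s\lambda_s(x_s,t_s)\qquad\text{with }p'(x_s,t_s)>0.$$

If $t_s=0$, choose $a_s=\pm1$ with $p(x_s+a_sv)>0$. If $t_s=1$, then $x_s+a_sv$ lies in the convex hull of $\{p>0\}$ for every $a_s\in[-1,1]$. As these latter $a_s$ vary, $\sum\lambda_sa_s$ covers a closed subinterval of $[-1,1]$ of length $2b\ge\frac23$. This interval contains $\frac13$ or $-\frac13$, which proves the claim.

Now take $p(x)=\prod_i\frac1{30}\cos^2(\pi x_i/60)$ on $[-30,30]^d$. Its mean is zero. For $|u|\le6$, the Cauchy–Schwarz inequality gives
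$$\Delta(p,u)\le\|\sqrt p(\cdot+u)-\sqrt p\|_2\le\|\partial_u\sqrt p\|_2=\pi|u|/60<\tfrac13.$$
The first assertion follows.

For the second, replace the $y_i$ by nearby dyadic rationals, keeping the zeros. This changes $\sum y_iv_i$ by at most $1$. If all $y_i$ lie in $2^{-j}\mathbb Z$, add $\pm2^{-j}$ to those outside $2^{-j+1}\mathbb Z$, with signs from the first assertion. This changes the sum by at most $30\cdot2^{-j}$. Repeat until all $y_i$ are integers. ∎

### 4.3. Bounded integral primitives

The point of the next lemma is that the bound on $\beta$ does not depend on $R$.

**Lemma 4.2.** *Let $N$ be admissible. For every $R$, there are $\rho\ge R$ and $0<\theta\le1$ with the following property.*

*Let $Y\subset\Gamma$ be finite. Let $c$ be an integral $N$–cochain, and let $\bar c$ and $b$ be real cochains of degrees $N$ and $N-1$. On simplices of diameter at most $\rho$, suppose that*
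$$\delta c=0,\qquad c=\bar c-\delta b,\qquad|\bar c|\le\theta,\qquad|b|\le N,$$
*and that $c,\bar c,b$ vanish on those simplices that are disjoint from $Y$.*

*Then there is an integral cochain $\beta$ such that, on simplices of diameter at most $R$,*
$$\delta\beta=c,\qquad|\beta|\le2N+2,\qquad\beta(\sigma)=0\ \text{ if }d(\sigma,Y)>\rho.$$

*Proof.* The operators below are equivariant and are fixed once $R$ is fixed. They are applied a fixed number of times to finitely many orbits. We choose $\rho$ last, so large that all simplices that occur in evaluating a formula lie within $\rho/2$ of the starting point. The hypotheses then apply to all of them.

Since $N>n$, the map $\varphi$ vanishes on $C_N$. By (4.1), the cochains
$$\beta_0=c\circ h\qquad\text{and}\qquad u=\bar c\circ h-b$$
are both primitives of $c$. The first is integral. Choose $\theta$ so that $\theta\|h\sigma\|_1\le1$ for all $(N-1)$–simplices of diameter at most $R$. On these simplices, $|u|\le N+1$.

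The difference $z=u-\beta_0$ is a cocycle. With $w=z\circ h$, equation (4.1) gives
$$z=z\circ\psi\varphi+\delta w.$$
We write $\lfloor\cdot\rfloor$ and $\{\cdot\}$ for integer and fractional parts.

*Case 1: $N\ge n+2$.* Here $\varphi$ vanishes on $C_{N-1}$, so $z=\delta w$. Set
$$\beta=\beta_0+\delta\lfloor w\rfloor=u-\delta\{w\}.$$
This is an integral primitive of $c$, and $|\beta|\le2N+1$. It vanishes far from $Y$ by the choice of $\rho$.

*Case 2: $N=n+1$.* Fix free $\Gamma$–invariant $\mathbb Z$–bases of $P_n$ and $P_{n-1}$. Choose a finite union $E$ of orbits of basis elements of $P_n$, and a number $A\ge1$, such that $\varphi\sigma\in\mathbb Z[E]$ and $\|\varphi\sigma\|_1\le A$ for all $n$–simplices of diameter at most $R$.

Since $P_{n+1}=0$ and $H_n(\Gamma;\ell^2\Gamma)=0$, the boundary map is injective on $\ell^2(E)$. Hence the restrictions to $E$ of coboundaries of finitely supported cochains are dense in $\ell^2(E)$. So we can choose, equivariantly in $e\in E$, finitely supported real cochains $v_e$ on $P_{n-1}$ such that
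$$s_e=(1_e-\delta v_e)|_E\qquad\text{satisfies}\qquad\|s_e\|_2\le\frac1{31A}.$$
These choices depend only on $R$, and each $s_e$ has finite support.

Let $y=z\circ\psi$ on $E$. Because $Y$ is finite, $y$ has finite support. Lemma 4.1 gives an integer-valued function $m$, supported in the support of $y$, with
$$\Big\|\sum_e(y(e)-m(e))s_e\Big\|_\infty\le\frac1A.$$
Put $v=\sum_e(y(e)-m(e))v_e$. The last inequality says that $|y-m-\delta v|\le1/A$ on $E$.

Extend $m$ by zero to the basis of $P_n$. It is a cocycle, since $P_{n+1}=0$. Therefore
$$\beta=\beta_0+m\circ\varphi+\delta\lfloor w+v\circ\varphi\rfloor$$
is an integral primitive of $c$. On simplices of diameter at most $R$, we have $\beta_0=u-y\circ\varphi-\delta w$, and so
$$\beta=u-(y-m-\delta v)\circ\varphi-\delta\{w+v\circ\varphi\}.$$
It follows that $|\beta|\le(N+1)+1+N$. Finally, $m$ and $v$ are supported within a distance of $Y$ that depends only on $R$, so $\beta$ vanishes far from $Y$. ∎

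### 4.4. Removing one dimension

We now prove (4.2). Suppose that $N$ is admissible and $\operatorname{asdim}\Gamma\le N$. Note that $N\ge2$.

An *$(r,\varepsilon)$–map* is a map $f$ from $\Gamma$ to the probability vectors on some set such that:

- $\|f(x)-f(y)\|_1\le\varepsilon$ whenever $d(x,y)\le r$;
- if $\operatorname{diam}S\le r$, then $\operatorname{supp}f(S):=\bigcup_{x\in S}\operatorname{supp}f(x)$ has at most $N+1$ elements;
- the sets $\{x\mid f(x)(t)>0\}$ are uniformly bounded.

Such maps exist for all $r$ and $\varepsilon$. Indeed, take a cover as in the definition of asymptotic dimension at a scale $r'\gg r$, and normalize the functions $\max\{0,r'/4-d(x,U)\}$ associated to its members $U$. The sets $\operatorname{supp}f(S)$ and their subsets form a simplicial complex of dimension at most $N$, the *nerve* of $f$. We order its vertices and give its simplices the $\ell^1$ metric.

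**The two scales.** Let $\Lambda\ge1$ be a constant depending only on $N$, specified below. Given $r$, choose an $(r,\varepsilon)$–map $g$ with $\varepsilon<1/(N\Lambda)$, and let $L$ be its nerve. For each vertex $v$ of $L$, choose $x_v\in\Gamma$ with $g(x_v)(v)>0$.

There is an $R$ such that $d(x,x_v)\le R$ whenever $g(x)(v)>0$, and such that the points $x_v$ belonging to any simplex of $L$ form a set of diameter at most $R$. We use $v\mapsto x_v$ to evaluate cochains of $C_*$ on the simplices of $L$.

Let $\rho$ and $\theta$ be given by Lemma 4.2 for this $R$. Choose a $(5\rho,\theta)$–map $f$, with nerve $T$. For each $x$, choose a vertex $\kappa x\in\operatorname{supp}f(x)$, which we also view as a probability vector.

**The obstruction cocycles.** Fix an $N$–simplex $\tau=(t_0,\dots,t_N)$ of $T$. For probability vectors $p_0,\dots,p_N$, let
$$[p_0,\dots,p_N]=\det\big(p_i(t_j)\big).$$
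This has absolute value at most $1$. If $p_0,\dots,p_{N+1}$ are supported in one simplex of $T$, then
$$\sum_i(-1)^i[p_0,\dots,\widehat{p_i},\dots,p_{N+1}]=0.$$
If that simplex is $\tau$, this follows by adjoining a column of ones, which is the sum of the other columns. Otherwise each of the determinants has a zero column.

Define
$$\begin{aligned}
c_\tau(x_0,\dots,x_N)&=[\kappa x_0,\dots,\kappa x_N],\\
\bar c_\tau(x_0,\dots,x_N)&=[f(x_0),\dots,f(x_N)],\\
b_\tau(x_0,\dots,x_{N-1})&=\sum_i(-1)^i[\kappa x_0,\dots,\kappa x_i,f(x_i),\dots,f(x_{N-1})].
\end{aligned}$$
On simplices of diameter at most $\rho$, we have $\delta c_\tau=0$, and the prism identity gives $c_\tau=\bar c_\tau-\delta b_\tau$. Clearly $|b_\tau|\le N$. Subtracting the first row from the others shows that $|\bar c_\tau|\le\theta^N\le\theta$. All three cochains vanish on such a simplex unless it meets the finite set
$$Y_\tau=\{x\mid\tau\subset\operatorname{supp}f(B(x,\rho))\}.$$
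Let $\beta_\tau$ be the primitive of $c_\tau$ given by Lemma 4.2.

For a simplex $\sigma$ of $L$, let $S_\sigma$ be the $2\rho$–neighborhood of $\{x_v\mid v\in\sigma\}$, and set $T_\sigma=\operatorname{supp}f(S_\sigma)$. Since $\operatorname{diam}S_\sigma\le5\rho$, this is a simplex of $T$. It increases with $\sigma$. If $\beta_\tau(\sigma)\ne0$, then $\tau\subset T_\sigma$, and so $\tau=T_\sigma$. For an $(N-1)$–simplex $\sigma$, put $\beta(\sigma)=\beta_{T_\sigma}(\sigma)$ if $\dim T_\sigma=N$, and $\beta(\sigma)=0$ otherwise.

**The modified map.** The assignment $v\mapsto\kappa x_v$ defines a simplicial map $\kappa\colon L\to T$ with $\kappa(\sigma)\subset T_\sigma$. We change it to a map $\kappa'\colon L\to T^{(N-1)}$ with the same property.

Keep $\kappa$ on the $(N-2)$–skeleton, and on each $(N-1)$–simplex $\sigma$ with $\beta(\sigma)=0$. On each remaining $(N-1)$–simplex, modify $\kappa$ relative to $\partial\sigma$ by adding a sphere that maps to $\partial T_\sigma$ with degree $-\beta(\sigma)$.

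Now let $\lambda$ be an $N$–simplex. If $\dim T_\lambda<N$, nothing has changed on $\partial\lambda$, and we keep $\kappa$ on $\lambda$. Otherwise, let $\tau=T_\lambda$. Then $\beta=\beta_\tau$ on the faces of $\lambda$, so $\kappa'\colon\partial\lambda\to\partial\tau$ has degree
$$c_\tau(\lambda)-\delta\beta_\tau(\lambda)=0.$$
By Hopf's theorem, it extends to a map $\lambda\to\partial\tau$.

Each of these extension problems is determined by a map between ordered vertex sets of size at most $N+1$ and by at most $N+1$ integers bounded by $2N+2$. There are finitely many such data. Choose one piecewise linear solution for each, first on $(N-1)$–simplices and then on $N$–simplices. Then $\kappa'$ is $\Lambda$–Lipschitz on every simplex, with $\Lambda$ depending only on $N$.

**The new cover.** Let $F=\kappa'\circ g$, and set
$$U_t=\{x\mid F(x)(t)\ge1/N\}$$
for each vertex $t$ of $T$. Each $F(x)$ has at most $N$ nonzero coordinates, so these sets cover $\Gamma$. Each point of $U_t$ lies within $R+2\rho$ of $\{x\mid f(x)(t)>0\}$, so they are uniformly bounded.

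If $d(x,y)\le r$, then $g(x)$ and $g(y)$ lie in one simplex of $L$. Hence $\|F(x)-F(y)\|_1\le\Lambda\varepsilon<1/N$. So if a set of diameter at most $r$ contains $x$ and meets $U_t$, then $F(x)(t)>0$. There are at most $N$ such $t$. Since $r$ was arbitrary, $\operatorname{asdim}\Gamma\le N-1$. This proves (4.2) and Theorem C. ∎

## 5. Proof of Theorem A

For part 1, Proposition 1.1 shows that $\operatorname{asdim}\Gamma$ is finite. Theorem B and Theorem C with $n=D-k$ then give both bounds.

To see that they are sharp, let $G=\mathrm{PSL}(k+1,\mathbb R)$. The block diagonal subgroup $\mathrm{GL}^+(k,\mathbb R)$ acts transitively on a totally geodesic subspace of codimension $k$. A torsion-free cocompact lattice $\Gamma$ in this subgroup has cohomological and asymptotic dimension $D-k$. Projection to the subspace does not increase displacements, so the injectivity radius of $\Gamma\backslash X$ is bounded below.

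For part 2, pass to a torsion-free subgroup of finite index. It has type FP and cohomological dimension $n=D-q$, by [BS], Margulis' arithmeticity theorem, and the cusp decomposition in rank one. By Proposition 1.1, $n\le\operatorname{asdim}\Gamma<\infty$. The $\ell^2$–Betti numbers of a lattice vanish outside degree $D/2$ [Bo], [ChG]. So Theorem C gives $\operatorname{asdim}\Gamma=n$ unless $q=D/2$.

Suppose that $q=D/2$. Since $q\le k\le D/2$, the space $X$ is a product of $k=q$ hyperbolic planes. An irreducible lattice in a power of $\mathrm{PSL}(2,\mathbb R)$ has $\mathbb Q$–rank at most $1$. Hence $\Gamma$ is virtually a product of $k$ free groups, and $\operatorname{asdim}\Gamma\le k=n$. ∎

*Proof of Corollary 1.2.* For genus $g\le2$, the first statement is proved in [BF]. Let $g\ge3$. The mapping class group is virtually of type FP, with virtual cohomological dimension $n=4g-5$ if $p=0$ and $n=4g-4+p$ if $p>0$ [Ha]. Its asymptotic dimension is finite [BBF], and its $\ell^2$–Betti numbers vanish outside degree $3g-3+p$ [Mc], [Ki]. Since $n>3g-3+p$, Theorem C and Proposition 1.1 apply to a torsion-free subgroup of finite index.

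For a closed aspherical $n$–manifold with $n\ge1$, pass to an orientable cover. Then $H_n(\Gamma;\ell^2\Gamma)=H^0(\Gamma;\ell^2\Gamma)=0$, and the same two results apply whenever $\operatorname{asdim}\Gamma$ is finite. ∎
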